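\documentclass{amsart}

\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\KU}{KU}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sq}{Sq}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
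\newcommand{\X}{\mathbb{X}}
\newcommand{\mfp}{\mathfrak{p}}
\newcommand{\cham}{\overline{\mathfrak{a}^+}}
\newcommand{\bd}{\partial_\infty}

\title[Homological restrictions on Anosov subgroups]{Homological restrictions on Anosov subgroups of $\SL(d,\C)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $d=2k$ and let $n\ge 2$. We prove that $\SL(d,\C)$ contains a $P_k$-Anosov subgroup with nonzero rational homology in degree $n$ if and only if $2^{\lfloor n/2\rfloor}$ divides $d$. Earlier bounds on $n$ were linear in $d$. By the same method, for every $d$ the rational homology of a Borel Anosov subgroup of $\SL(d,\R)$ or $\SL(d,\C)$ vanishes above degree $2\log_2(d+1)+3$. We also bound the mod $2$ cohomological dimension of $P_k$-Anosov subgroups of $\SL(2k,\R)$, and we show that one-ended Borel Anosov subgroups of $\Sp(2m,\C)$ and $\SL(4m+2,\C)$ have planar boundary.
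\end{abstract}

\maketitle

\section{Introduction}

The Anosov subgroups of Labourie \cite{Lab06} and Guichard--Wienhard \cite{GW12} extend convex cocompactness to Lie groups of higher rank. A finitely generated subgroup $\Gamma$ of $\SL(d,\R)$ or $\SL(d,\C)$ is ($P_k$- or) $\{k\}$-Anosov, where $k\le d/2$, if the ratio of the $k$-th and $(k+1)$-st singular values of its elements grows exponentially in word length. It is Borel Anosov if this holds for every $k$. Such a group is hyperbolic, and its boundary embeds in a flag manifold as a set of pairwise antipodal flags.

This embedding limits the size of $\Gamma$. Canary--Tsouvalas \cite{CT20} proved that a torsion-free $\{k\}$-Anosov subgroup of $\SL(d,\R)$ has cohomological dimension at most $d-k$, apart from four cases with $d=2k$, where the bound is $k+1$. Tsouvalas--Zhu \cite{TZ24} obtained restrictions of this kind for relatively Anosov groups. Kassel--Tholozan \cite[\S5]{KT24} gave the bound $2k+1$ for $\{k\}$-Anosov subgroups of $\SL(2k,\C)$, and used it to rule out compact quotients of homogeneous spaces. These estimates come from counting dimensions, and they leave the problem of finding the true bound. We study that problem in the following form.

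\begin{question}\label{q:main}
What is the largest degree in which a $\{k\}$-Anosov subgroup of $\SL(2k,\C)$ can have nonzero rational homology? Can this degree grow linearly in $d$ for Borel Anosov subgroups of $\SL(d,\R)$ or $\SL(d,\C)$?
\end{question}

Our main result settles the first part for every $k$.

\begin{theorem}\label{thm:main}
Let $d=2k$ and let $n\ge2$.
\begin{enumerate}
\item[(i)] If $\Gamma$ is a $\{k\}$-Anosov subgroup of $\SL(d,\C)$ and $H_n(\Gamma;\Q)\ne0$, then $2^{\lfloor n/2\rfloor}$ divides $d$.
\item[(ii)] If $2^{\lfloor n/2\rfloor}$ divides $d$, then some $\{k\}$-Anosov subgroup of $\SL(d,\C)$ is isomorphic to the fundamental group of a closed orientable hyperbolic $n$-manifold.
\end{enumerate}
\end{theorem}

So if $2^\nu$ is the largest power of $2$ dividing $k$, the largest degree is exactly $2\nu+3$. The second part of the question has a negative answer.

\begin{theorem}\label{thm:borel}
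Let $\Gamma$ be a Borel Anosov subgroup of a connected complex simple Lie group $G$, and suppose that $H_n(\Gamma;\Q)\neq0$.
\begin{enumerate}
\item[(i)] If $G=\SL(d,\C)$, then $2^{\lfloor n/2\rfloor}$ divides $d$ when $d$ is even, and divides $d^2-1$ when $d$ is odd. In both cases $n\le 2\log_2(d+1)+3$.
\item[(ii)] In general, $2^{\lfloor n/2\rfloor}$ divides $\dim_\C G+f$, where $f$ is the number of simple roots fixed by the opposition involution.
\end{enumerate}
\end{theorem}

This covers split real groups, since a Borel Anosov subgroup of such a group is Borel Anosov in the complexification. Both theorems apply to all finite index subgroups of $\Gamma$. By \cite{Luc94}, the same restrictions therefore hold for the degrees of nonzero $\ell^2$-Betti numbers.

For $d\not\equiv0,\pm1$ mod $8$, Borel Anosov subgroups of $\SL(d,\R)$ are known to be virtually free or surface groups \cite{CT20,Tso20,Dey25}. For the other values of $d$, and over $\C$, the best earlier bounds we know of are linear in $d$. Logarithmic growth is the least that antipodality alone could impose: Evans--Riestenberg \cite{ER25} used spinors to construct antipodal spheres of dimension roughly $2\log_2 d$ in the manifold of full flags of $\R^d$, for $d$ a power of $2$.

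\medskip

Our starting point is the argument by which Dey--Greenberg--Riestenberg \cite{DGR24}, following \cite{Tso20,Dey25}, restricted the Anosov subgroups of real symplectic groups. They detect antipodality by a minor that changes sign under inversion, so that no path of antipodal configurations joins a configuration to its inverse. We replace the minor by an invertible \emph{matrix} that changes sign under inversion, and we replace the intermediate value theorem by $\Z/2$-equivariant $K$-theory. If the boundary of $\Gamma$ is a sphere, this leads to a classical computation on a real projective space. The difficulty is that a homology class of $\Gamma$ need not come from a sphere in the boundary. We get around this by squaring the class and using the Adams operation $\psi^2$.

The same sign change, read in mod $2$ cohomology, restricts the boundary itself.

\begin{theorem}\label{thm:boundary}
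Let $\Gamma$ be a torsion-free $\{k\}$-Anosov subgroup of $\SL(2k,\R)$, and let $q=2^\nu$ be the largest power of $2$ dividing $k$.
\begin{enumerate}
\item[(i)] The cohomological dimension of $\Gamma$ over $\F_2$ is at most $q+1$. This bound is attained whenever $q\le 8$.
\item[(ii)] If $q=2$, then each connected component of $\bd\Gamma$ embeds in $S^2$, and $\bd\Gamma$ does not properly contain a $2$-sphere.
\end{enumerate}
The conclusions of {\rm(ii)} also hold for $\{k\}$-Anosov subgroups of $\SL(2k,\C)$ and of $\Sp(2m,\C)$ when $k$ is odd.
\end{theorem}

For $q=1$, part (i) follows from \cite{Tso20}. The assertion about $2$-spheres for complex symplectic groups is due to Pozzetti--Tsouvalas \cite{PT24}. They also raised the question of whether Kleinian groups play, over $\C$, the role that free and surface groups play in the results above. Part (ii) shows that a one-ended Borel Anosov subgroup of $\Sp(2m,\C)$ or $\SL(4m+2,\C)$ has planar boundary, as a Kleinian group does. If it is also cubulated and its boundary is not $S^2$, then it is virtually a convex cocompact Kleinian group, by a theorem of Ha\"{\i}ssinsky \cite{Hai15}. For these Lie groups, the general one-ended case is reduced to the analogue of Cannon's conjecture for planar boundaries, which we neither prove nor use.

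Over $\R$ our answer is not quite complete. Write $\nu=4a+b$ with $0\le b\le3$, and let $\rho(k)=8a+2^b$ be the Radon--Hurwitz number. The largest degree of nonzero rational homology among $\{k\}$-Anosov subgroups of $\SL(2k,\R)$ lies between $\rho(k)+1$ and $\min(q+1,2\nu+3)$; see Proposition~\ref{prop:examples}. These numbers agree when $\nu\le3$ or $\nu\equiv3$ mod $4$, and otherwise differ by at most $2$. We do not claim that Theorem~\ref{thm:borel} is sharp. Our logarithmic bounds concern Betti numbers, and we do not prove them for cohomological dimension.

Radon--Hurwitz numbers and $K$-theory have appeared in neighboring problems. In \cite{ER25} they show that certain antipodal spheres cannot be enlarged. Kobayashi--Yoshino \cite{KY05} and Kassel--Morita--Tholozan \cite{KMT26} use them to study compact quotients, and Kannaka--Tojo \cite{KanT} relate these numbers to proper actions of connected groups. Our divisibility argument uses Atiyah's power operations \cite{Ati66} and is in the spirit of the non-embedding theorems of Atiyah--Hirzebruch \cite{AH59}. Its mod $2$ version adapts the embedding obstructions of van Kampen and Wu \cite{Wu65}, which Bestvina--Kapovich--Kleiner \cite{BKK02} brought into group theory.

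\subsection*{Outline of the paper}
In \S\ref{sec:prelim} we prove two general restrictions. Theorem~\ref{thm:regular} concerns the homology of regular subgroups of any semisimple group, and Theorem~\ref{thm:odd} concerns boundaries of hyperbolic groups. In \S\ref{sec:restrictions} we verify their hypotheses by short matrix computations, which gives the upper bounds stated above. The examples are constructed in \S\ref{sec:examples} from spin representations. In \S\ref{sec:proper} we determine the possible homological degrees of groups acting properly on $\SL(d,\C)/\SL(d-1,\C)$.

\section{Preliminaries}\label{sec:prelim}

Let $G$ be a connected semisimple linear real Lie group, with maximal compact subgroup $K$, symmetric space $\X=G/K$ and Cartan decomposition $\mathfrak g=\mathfrak k\oplus\mfp$. Choose a maximal abelian subspace $\mathfrak a\subset\mfp$ and a closed Weyl chamber $\cham$, with set of simple roots $\Delta$. Let $w_0$ be the longest element of the Weyl group. The opposition involution $\mathrm i=-w_0$ preserves $\cham$ and permutes $\Delta$. The Cartan projection $\mu\colon G\to\cham$ is defined by $g\in K\exp(\mu(g))K$. It satisfies
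\begin{equation}\label{eq:cartan}
\|\mu(g_1gg_2)-\mu(g)\|\le\|\mu(g_1)\|+\|\mu(g_2)\|.
\end{equation}

Fix a nonempty $\mathrm i$-invariant subset $\Theta\subset\Delta$, and put
\[
\lambda(v)=\min_{\alpha\in\Theta}\alpha(v)\qquad\text{for } v\in\cham .
\]
Each $\Ad(K)$-orbit in $\mfp$ meets $\cham$ exactly once, so $\lambda$ extends to a continuous $\Ad(K)$-invariant function on $\mfp$. Since $\Theta$ is $\mathrm i$-invariant, $\lambda(-v)=\lambda(v)$.

A discrete subgroup $\Gamma<G$ is \emph{$\Theta$-regular} if $\lambda(\mu(\gamma))\to\infty$ as $\gamma$ leaves every finite subset of $\Gamma$. It is \emph{$\Theta$-Anosov} if it is finitely generated and $\lambda(\mu(\gamma))\ge c|\gamma|-c'$ for some $c,c'>0$, where $|\gamma|$ is the word length. By \cite{KLP18,BPS19} this agrees with the definition in \cite{GW12}, and it implies that $\Gamma$ is hyperbolic. Borel Anosov means $\Delta$-Anosov. For $\SL(d,\R)$ and $\SL(d,\C)$ we number the simple roots $1,\dots,d-1$ and abbreviate $\{k,d-k\}$ to $\{k\}$.

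\subsection{Matrices that change sign under inversion}

Fix an $\mathrm i$-invariant vector $h\in\cham$ such that the simple roots that are positive on $h$ are exactly those in $\Theta$. Set
\[
K^\pm=\{g\in K:\ \Ad(g)h=\pm h\}.
\]
Any representative $w\in K$ of $w_0$ lies in $K^-$. Thus $K^+\cup K^-$ is a compact group containing $K^+$ with index $2$.

\begin{definition}
A virtual character $\chi$ of $K$ is \emph{$\Theta$-balanced} if it vanishes on $K^-$.
\end{definition}

Write such a $\chi$ as the difference of the characters of two unitary representations $V$ and $V'$. Let $E=V\oplus V'$, and let $J$ be the operator on $E$ equal to $1$ on $V$ and to $-1$ on $V'$.

\begin{lemma}\label{lem:inversion}
If $\chi$ is $\Theta$-balanced, there is a continuous map $s$ from $\mfp$ to the Hermitian operators on $E$ such that
\begin{enumerate}
\item[(a)] $s(\Ad(g)v)=g\,s(v)\,g^{-1}$ for all $g\in K$;
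\item[(b)] $s(-v)=-J\,s(v)\,J$;
\item[(c)] $s(v)$ is invertible if $\lambda(v)>0$, and $s(0)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varepsilon$ be the character of $K^+\cup K^-$ equal to $\pm1$ on $K^\pm$. Since $J$ commutes with $K$, we can define a unitary representation $r$ of this group on $E$ by $r(g)=g$ on $K^+$ and $r(g)=Jg$ on $K^-$. On $K^-$ its character equals $\chi$, which is zero. Hence $r\cong r\otimes\varepsilon$, and the complex vector space
\[
\{S\in\operatorname{End}(E):\ r(g)Sr(g)^{-1}=\varepsilon(g)S\ \text{ for all } g\}
\]
contains an invertible element. This space is closed under taking adjoints, so its Hermitian elements are a real form of it. The determinant cannot vanish identically on that real form. We may therefore choose an invertible Hermitian $S$ in the space. It commutes with $K^+$, and $wSw^{-1}=-JSJ$.

For $g\in K$ and $v\in\cham$, set
\[
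s(\Ad(g)v)=\lambda(v)\,gSg^{-1}.
\]
If $\lambda(v)>0$, then every simple root vanishing on $v$ vanishes on $h$, so the stabilizer of $v$ in $K$ lies in $K^+$. Hence $s$ is well defined. It is continuous because $K\times\cham\to\mfp$ is a quotient map. Properties (a) and (c) are clear. For $v\in\cham$ we have $-v=\Ad(w)(\mathrm i v)$, so $s(-v)=\lambda(v)wSw^{-1}=-Js(v)J$. Together with (a), this gives (b).
\end{proof}

\begin{remark}
The example to keep in mind is $G=\SL(2k,\C)$, with $\Theta=\{k\}$, $E=\C^{2k}$ and $J=1$. Here $v$ is a Hermitian matrix and $\lambda(v)$ is the gap between its two middle eigenvalues. One can take $s(v)$ to be $\lambda(v)$ on the span of the top $k$ eigenvectors and $-\lambda(v)$ on the span of the bottom $k$. Inverting $\exp(v)$ exchanges these two spaces. Property (b) plays the role that the sign rule for antiprincipal minors plays in \cite{DGR24}.
\end{remark}

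\subsection{Restrictions on regular subgroups}

This subsection is devoted to the following result, which requires neither hyperbolicity nor a boundary map.

\begin{theorem}\label{thm:regular}
Let $\Gamma<G$ be a torsion-free $\Theta$-regular subgroup such that $H_n(\Gamma;\Z)$ is finitely generated and infinite. Then $2^{\lfloor n/2\rfloor}$ divides $\chi(1)$ for every $\Theta$-balanced virtual character $\chi$.
\end{theorem}

We first recall what we need from $K$-theory; see \cite{Seg68}. For a locally compact space $Z$, let $\KU(Z)$ be its complex $K$-theory in degree zero with compact supports. The Chern character identifies $\KU(Z)\otimes\Q$ with $\bigoplus_j H_c^{2j}(Z;\Q)$. The class $j!\ch_j(a)$ is the image of an integral class, and the Adams operation $\psi^2$ satisfies $\ch_j(\psi^2a)=2^j\ch_j(a)$.

Suppose now that $Z$ carries an involution. By a \emph{cycle} on $Z$ we mean an equivariant $\Z/2$-graded Hermitian vector bundle together with an equivariant odd Hermitian endomorphism. The \emph{support} of the cycle is the closed set where the endomorphism is not invertible. A cycle with compact support defines a class in the equivariant group $\KU_{\Z/2}(Z)$. In the graded tensor product of two cycles, the square of the endomorphism is the sum of the two squares. So the support of a product lies in the intersection of the supports.

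Let $\R_-$ and $\C_-$ be the sign representations of $\Z/2$. If the involution of $Z$ is trivial, every class in $\KU_{\Z/2}(Z)$ is uniquely of the form $b_0+b_1\C_-$ with $b_0,b_1\in\KU(Z)$. We define its \emph{trace} by
\[
\tr(b_0+b_1\C_-)=b_0-b_1 .
\]

\begin{lemma}\label{lem:divisible}
Let $Z$ have the trivial involution, and let $\eta\in\KU_{\Z/2}(Z\times\R_-^m)$. Then $\tr(\eta|_{Z\times\{0\}})\in 2^{\lceil m/2\rceil}\KU(Z)$.
\end{lemma}

\begin{proof}
Let $T$ be any locally compact space with an involution. By equivariant Bott periodicity \cite[\S3]{Seg68}, the restriction to $T\times\{0\}$ of a class in $\KU_{\Z/2}(T\times\C_-)$ is $1-\C_-$ times a class in $\KU_{\Z/2}(T)$. Multiplication by $1-\C_-$ doubles traces. Applying this $\lfloor m/2\rfloor$ times reduces the lemma to the trivial case $m=0$ and the case $m=1$.

For $m=1$, write $\eta|_{Z\times\{0\}}=b_0+b_1\C_-$ and forget the involution. The restriction $\KU(Z\times\R)\to\KU(Z)$ factors through $\KU(Z\times[0,\infty))=0$. Thus $b_0+b_1=0$, and the trace is $2b_0$.
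\end{proof}

The next lemma is Atiyah's description of $\psi^2$ \cite{Ati66}.

\begin{lemma}\label{lem:square}
Let $a\in\KU(Z)$, and let $\Z/2$ act on $Z\times Z$ by exchanging the factors. There is a compactly supported cycle $P_a$ on $Z\times Z$ whose restriction to the diagonal has trace $\psi^2a$.
\end{lemma}

\begin{proof}
Write $a=A_0-A_1$, where $A_0,A_1$ are bundles on the one-point compactification $Z^+$ that are isomorphic near infinity. Cutting off the isomorphism makes $A_0\oplus A_1$ a compactly supported cycle on $Z$. Let $P_a$ be its external graded tensor square, with the involution that exchanges the two factors according to the Koszul sign rule.

Since $\KU(Z)$ injects into $\KU(Z^+)$, the trace on the diagonal can be computed from the bundles alone. The involution exchanges $A_0\otimes A_1$ with $A_1\otimes A_0$, so the odd part contributes nothing. It acts by the flip on $A_0\otimes A_0$ and by minus the flip on $A_1\otimes A_1$. As $\psi^2A=\mathrm{Sym}^2A-\Lambda^2A$ for any bundle $A$, the trace is $\psi^2A_0-\psi^2A_1$.
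\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:regular}]
Let $X=\Gamma\backslash\X$. Choose a real vector bundle $Z\to X$ with a connection, and a trivialization $TX\oplus Z\cong X\times\R^N$. After adding trivial summands, we may assume that $N=n+2j$ with $j\ge1$. The total space $Z$ is an orientable $N$-manifold homotopy equivalent to $X$, so Poincar\'e duality gives
\begin{equation}\label{eq:duality}
H_c^{2j}(Z;\Z)\cong H_n(\Gamma;\Z).
\end{equation}

We first describe the space of pairs. Let $\widetilde Z\to\X$ be the pullback of $Z$, and let
\[
Y=\Gamma\backslash(\widetilde Z\times\widetilde Z),
\]
with the involution that exchanges the factors. An ordered pair of points of $\X$ can be written uniquely as $(\exp_x(-v),\exp_x(v))$, where $x$ is its midpoint and $v\in T_x\X$. Given two points of $\widetilde Z$ over this pair, transport them along the geodesic to vectors $z_-,z_+$ in the fiber over $x$. Assign to them the point $(z_++z_-)/2$ of $Z$ and the vector $(v,z_+-z_-)\in\R^N$. This defines an equivariant homeomorphism
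\begin{equation}\label{eq:pairs}
Y\cong Z\times\R_-^N,
\end{equation}
which takes the diagonal copy of $Z$ identically to $Z\times\{0\}$.

Next we build a cycle $\xi$ on $Y\times\R_-$. Let $E=V\oplus V'$, $J$ and $s$ be as in Lemma~\ref{lem:inversion}. The principal $K$-bundle $\Gamma\backslash G\to X$ has associated bundles $\mathcal E=\mathcal V\oplus\mathcal V'$, and $TX$ is the bundle associated to $\mfp$. By property (a), each $v\in T_xX$ gives a Hermitian operator $s(v)$ on $\mathcal E_x$. Pull $\mathcal E$ back to $Y\times\R_-$ by the midpoint map. The even part of $\xi$ is $\mathcal E$ with the involution acting by $J$, and the odd part is $\mathcal E$ with the involution acting by $-J$. The endomorphism is given, from the even to the odd part, by
\[
s(v)+\sqrt{-1}\,t,\qquad t\in\R_- ,
\]
and by the adjoint in the other direction. It is equivariant because, by (b),
\[
\big(s(-v)-\sqrt{-1}\,t\big)J=-J\big(s(v)+\sqrt{-1}\,t\big).
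\]
Since $s(v)$ is Hermitian, (c) shows that $\xi$ is supported in $\{t=0,\ \lambda(v)=0\}$.

Now let $a\in\KU(Z)$. Pull back the cycle $P_a$ of Lemma~\ref{lem:square} along the natural map $Y\times\R_-\to Z\times Z$, and let $\eta$ be its product with $\xi$. We claim that $\eta$ has compact support. Choose a compact set $C\subset\widetilde Z$ such that $C\times C$ projects onto a set containing the support of $P_a$. Every point in the support of $\eta$ has $t=0$ and $\lambda(v)=0$, and is represented by a pair in $C\times\gamma C$ for some $\gamma\in\Gamma$. If this pair lies over $(g_1K,\gamma g_2K)$, then $2v$ is $\Ad(K)$-conjugate to $\mu(g_1^{-1}\gamma g_2)$. Here $g_1,g_2$ range over a compact subset of $G$. By \eqref{eq:cartan}, the condition $\lambda(v)=0$ bounds $\lambda(\mu(\gamma))$. As $\Gamma$ is $\Theta$-regular, only finitely many $\gamma$ occur, and the claim follows.

By \eqref{eq:pairs}, $\eta$ therefore defines a class in $\KU_{\Z/2}(Z\times\R_-^{N+1})$. On $Z\times\{0\}$ the endomorphism of $\xi$ vanishes, and $\xi$ is the virtual bundle $(\mathcal V+\mathcal V'\C_-)(1-\C_-)$. So the restriction of $\eta$ has trace $2(\mathcal V-\mathcal V')\psi^2a$. Since $\lceil(N+1)/2\rceil=j+\lfloor n/2\rfloor+1$, Lemma~\ref{lem:divisible} provides $b\in\KU(Z)$ with
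\begin{equation}\label{eq:main}
2(\mathcal V-\mathcal V')\,\psi^2a=2^{\,j+\lfloor n/2\rfloor+1}\,b .
\end{equation}

To finish, consider the group of leading terms
\[
L=\{\ch_j(a):\ a\in\KU(Z),\ \ch_i(a)=0\text{ for all }i<j\}\subset H_c^{2j}(Z;\Q).
\]
It spans $H_c^{2j}(Z;\Q)$, and $j!L$ lies in the image of $H_c^{2j}(Z;\Z)$. By \eqref{eq:duality} and our hypothesis, $L$ is a nonzero free abelian group of finite rank. Let $a$ be as in the definition of $L$, and apply the Chern character to \eqref{eq:main}. The virtual bundle $\mathcal V-\mathcal V'$ has rank $\chi(1)$. Hence $\ch_i(b)=0$ for $i<j$, and
\[
\ch_j(b)=\frac{\chi(1)}{2^{\lfloor n/2\rfloor}}\,\ch_j(a).
\]
Thus multiplication by the rational number $\chi(1)/2^{\lfloor n/2\rfloor}$ maps $L$ into itself. This number must be an integer.
\end{proof}

\subsection{Restrictions on the boundary}

In this subsection, cohomology of spaces is sheaf cohomology with coefficients in $\F_2$. For a metrizable space $A$, let $B(A)$ be the space of unordered pairs of distinct points of $A$. The double cover by ordered pairs defines a real line bundle $\ell$ on $B(A)$, and we put $u=w_1(\ell)$.

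\begin{definition}
An \emph{odd pairing of rank $j$} on $A$ is a continuous map $M$ from the ordered pairs of distinct points of $A$ to $\GL(j,\R)$ such that $M(y,x)=-M(x,y)$.
\end{definition}

An odd pairing of rank $j$ trivializes $\ell^{\oplus j}$, so that $(1+u)^j=1$. If $q$ is the largest power of $2$ dividing $j$, the terms of degree $q$ give
\begin{equation}\label{eq:height}
u^q=0 .
\end{equation}

\begin{lemma}\label{lem:wu}
Let $\Lambda$ be a compact metrizable space and let $A$ be the complement of a point of $\Lambda$. If $u^q=0$ on $B(A)$, then $H^m(\Lambda)=0$ for all $m>q$.
\end{lemma}

\begin{proof}
Let $m\geq1$ and let $a$ be a nonzero element of $H^m(\Lambda)=H_c^m(A)$. We show that $m\le q$. Fix $r>m+q+1$, and let $W$ be the quotient of $A\times A\times S^r$ by the involution $(x,y,z)\mapsto(y,x,-z)$. The diagonal gives a closed embedding $\iota$ of $D=A\times\R\mathrm P^r$ in $W$. We also write $u\in H^1(W)$ for the class of this double cover.

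On $W\setminus D$ the class $u$ is pulled back from $B(A)$. So $u^q$ lifts to the group $H^q_D(W)=\operatorname{Ext}^q(\iota_*\F_2,\F_2)$ of classes supported on $D$. A lift induces a map $H_c^m(D)\to H_c^{m+q}(W)$ whose composition with $\iota^*$ is multiplication by $u^q$. Hence $au^q$ lies in the image of $\iota^*$.

We now use Steenrod's computation of the cohomology of the quadratic construction \cite[Ch.~VII, VIII]{SE62}. In degrees less than $r$, the group $H_c^*(W)$ is spanned by transfers, which $\iota^*$ annihilates, and by classes $u^eP(b)$ with $e\ge0$ and $b\in H^l_c(A)$. Here $P(b)$ has degree $2l$, and
\[
\iota^*P(b)=\sum_{i=0}^l\Sq^i(b)\,u^{l-i}.
\]
This holds when $\Lambda$ is a finite polyhedron. It passes to all compact metrizable $\Lambda$ by continuity of cohomology, because the one-point compactification of $W$ is $S^r_+\wedge_{\Z/2}(\Lambda\wedge\Lambda)$.

It follows that there are classes $b_l\in H_c^l(A)$ with
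\[
au^q=\sum_{2l\le m+q}\ \sum_{i=0}^l\Sq^i(b_l)\,u^{m+q-l-i}.
\]
Let $l$ be the least index with $b_l\ne0$. The component of the right side in $H_c^l(A)\otimes H^*(\R\mathrm P^r)$ is $b_lu^{m+q-l}$, which is nonzero. Therefore $l=m$, and $2m\le m+q$.
\end{proof}

\begin{theorem}\label{thm:odd}
Let $\Gamma$ be a torsion-free hyperbolic group. Suppose that the complement of each point of $\bd\Gamma$ has an odd pairing of rank $j$, and let $q$ be the largest power of $2$ dividing $j$. Then $\Gamma$ has cohomological dimension at most $q+1$ over $\F_2$.

If $q=2$, then every connected component of $\bd\Gamma$ embeds in $S^2$, and $\bd\Gamma$ does not properly contain a $2$-sphere.
\end{theorem}

\begin{proof}
We may assume that $\Gamma$ is non-elementary. Its cohomological dimension over $\F_2$ is the largest $n$ with $H^n(\Gamma;\F_2\Gamma)\ne0$. By Bestvina--Mess \cite{BM91}, this group is the reduced cohomology of $\bd\Gamma$ in degree $n-1$. So the first assertion follows from \eqref{eq:height} and Lemma~\ref{lem:wu}.

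Let $q=2$. By \eqref{eq:height}, $u^2=0$ on $B(T)$ for every proper subset $T$ of $\bd\Gamma$. This excludes $T\cong S^2$, because the pairs of opposite points form a copy of $\R\mathrm P^2$ in $B(S^2)$ on which $u^2\neq0$.

It also excludes the two Kuratowski graphs $T=K_5$ and $T=K_{3,3}$, by van Kampen's argument, which we recall. In either graph, if a vertex does not lie on an edge $e$, then exactly two edges at that vertex are disjoint from $e$. The cells $e\times e'$, taken over unordered pairs of disjoint edges, thus form a mod $2$ cycle in $B(T)$. Let $\phi\colon T\to\R^2$ be a drawing with a single crossing, between two disjoint edges. Then $\phi(x)-\phi(y)$ is a section of $\ell\oplus\ell$ with exactly one zero on this cycle, and that zero is transverse. Hence $u^2=w_2(\ell\oplus\ell)\ne0$.

Nor can $\bd\Gamma$ itself be one of these graphs, since its branch points would form a finite $\Gamma$-invariant set. So $\bd\Gamma$ contains neither graph.

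A component of $\bd\Gamma$ with more than one point is the boundary of a one-ended quasiconvex subgroup; see \cite[\S7]{KB02}. It is therefore a locally connected continuum without cut points \cite{BM91,Swa96}. By Claytor's theorem \cite{Cla34}, such a continuum embeds in $S^2$ if it contains neither $K_5$ nor $K_{3,3}$.
\end{proof}

\section{Anosov subgroups of the special linear group}

\subsection{Restrictions on homology and on the boundary}\label{sec:restrictions}

To apply Theorem~\ref{thm:regular}, we need balanced characters whose degree is divisible by only a small power of $2$.

\begin{lemma}[Key Lemma]\label{lem:key}\leavevmode
\begin{enumerate}
\item[(i)] Let $G=\SL(d,\C)$ and $\Theta=\{k\}$, where $1\le k\le d/2$, and put $e=d-2k$. The character of $\SU(d)$ given by the Schur function of the partition $\delta=(e+1,e,\dots,1)$ is $\Theta$-balanced.
\item[(ii)] Let $G$ be a complex simple Lie group, and let $f$ be the number of simple roots fixed by $\mathrm i$. The character $g\mapsto\operatorname{trace}_\C\Ad(g)+f$ of $K$ is $\Delta$-balanced.
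\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take $h=\mathrm{Diag}(I_k,0_e,-I_k)$. An element of $K^-$ exchanges the eigenspaces of $h$ for $1$ and $-1$, so it has the block form
\[
g=\begin{bmatrix}0&0&*\\0&g_0&0\\ *&0&0\end{bmatrix}
\]
with $g_0$ of size $e$. For odd $m$, the matrices $g^m$ and $g_0^m$ have the same trace. All hook lengths of $\delta$ are odd. By the Murnaghan--Nakayama rule \cite[I.7]{Mac95}, the Schur function $s_\delta$ is then a polynomial in the odd power sums. Hence $s_\delta(g)=s_\delta(g_0)$. This is zero, because $\delta$ has more than $e$ parts. (For $e=0$ the statement is simply that $g$ has trace zero.)

(ii) Here $h$ is regular. So any $g\in K^-$ normalizes the Cartan subalgebra containing $h$, and acts on it by $w_0=-\mathrm i$, with trace $-f$. It takes the root space of each positive root to that of a negative root, and conversely. The root spaces therefore contribute nothing to the trace.
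\end{proof}

\begin{corollary}\label{cor:general}
Let $\Gamma$ be a $\{k\}$-Anosov subgroup of $\SL(d,\C)$, where $1\le k\le d/2$. If $H_n(\Gamma;\Q)\ne0$, then $2^{\lfloor n/2\rfloor}$ divides
\[
\prod_{\substack{i,j\ge0\\ i+j\le d-2k}}(d+j-i).
\]
\end{corollary}

\begin{proof}
By Selberg's lemma, $\Gamma$ has a torsion-free subgroup $\Gamma'$ of finite index, and $H_n(\Gamma';\Q)\ne0$ by transfer. Being hyperbolic, $\Gamma'$ has a finite classifying space. So $H_n(\Gamma';\Z)$ is finitely generated and infinite, and Theorem~\ref{thm:regular} applies to the character in Lemma~\ref{lem:key}(i). By the hook-content formula \cite[I.3]{Mac95}, the degree of that character is the displayed product divided by the product of the hook lengths.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main}{\rm(i)} and \ref{thm:borel}]
For $d=2k$ the product in Corollary~\ref{cor:general} is $d$. This proves Theorem~\ref{thm:main}(i) and the even case of Theorem~\ref{thm:borel}(i).

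For $d=2k+1$ the product is $(d-1)d(d+1)$, so $2^{\lfloor n/2\rfloor}$ divides $d^2-1$. One of the numbers $d\pm1$ is twice an odd number. Hence $2^{\lfloor n/2\rfloor}\le2(d+1)$ for either parity of $d$, which gives $n\le2\log_2(d+1)+3$.

Theorem~\ref{thm:borel}(ii) follows from Theorem~\ref{thm:regular} and Lemma~\ref{lem:key}(ii), after passing to a torsion-free subgroup of finite index as above.
\end{proof}

\begin{proof}[Proof of the restrictions in Theorem \ref{thm:boundary}]
Passing to a subgroup of finite index does not change the boundary, so we may assume in all cases that $\Gamma$ is torsion-free. By Theorem~\ref{thm:odd}, it suffices to construct an odd pairing of the right rank on $A=\bd\Gamma\setminus\{x_0\}$, for each $x_0\in\bd\Gamma$.

Let $\Gamma<\SL(2k,\mathbb K)$ be $\{k\}$-Anosov, where $\mathbb K=\R$ or $\C$. Its boundary map assigns to each $x\in\bd\Gamma$ a $k$-plane $\tau_x$, depending continuously on $x$, with $\tau_x\oplus\tau_y=\mathbb K^{2k}$ for $x\ne y$ \cite{GW12}. Choose coordinates in which $\tau_{x_0}=\mathbb K^k\oplus0$. For $x\in A$ there is a unique $k\times k$ matrix $U_x$ with $\tau_x=\{(U_xz,z):z\in\mathbb K^k\}$. For distinct $x,y\in A$, transversality says that $M(x,y)=U_x-U_y$ is invertible. This is an odd pairing, of rank $k$ if $\mathbb K=\R$ and of rank $2k$ if $\mathbb K=\C$.

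Now let $\Gamma<\Sp(2m,\C)$ be $\{k\}$-Anosov with $k$ odd. The boundary map gives isotropic $k$-planes $\tau_x$, and the symplectic form $\omega$ pairs $\tau_x$ with $\tau_y$ nondegenerately for $x\ne y$. Fix a basis of $\tau_{x_0}$. For $x\in A$, let $e_1(x),\dots,e_k(x)$ be the basis of $\tau_x$ that is dual to it under $\omega$. Set
\[
M(x,y)=\det\big(\omega(e_i(x),e_j(y))\big)_{i,j}\in\C^\times\subset\GL(2,\R).
\]
Then $M(y,x)=(-1)^kM(x,y)$, which is the sign rule of \cite{DGR24} over $\C$. So $M$ is an odd pairing of rank $2$.
\end{proof}

\subsection{Examples from spin representations}\label{sec:examples}

The examples are classical; compare the exceptional cases in \cite{CT20} and the spinor spheres in \cite{ER25}. The next proposition proves Theorem~\ref{thm:main}(ii). Since $\rho(k)=q$ for $q\le8$, it also shows that the bound in Theorem~\ref{thm:boundary}(i) is attained in that range.

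\begin{proposition}\label{prop:examples}
Let $n\ge2$. Suppose that either $\mathbb K=\C$ and $2^{\lfloor n/2\rfloor}$ divides $2k$, or $\mathbb K=\R$ and $n\le\rho(k)+1$. Then $\SL(2k,\mathbb K)$ has a $\{k\}$-Anosov subgroup isomorphic to the fundamental group of a closed orientable hyperbolic $n$-manifold.
\end{proposition}

\begin{proof}
Let $\mathcal C$ be the even Clifford algebra of a form of signature $(n,1)$; see \cite[Ch.~I]{LM89}. It has a complex module of dimension $2^{\lfloor n/2\rfloor}$. It is also isomorphic to the algebra of $2\times2$ matrices over the Clifford algebra with $n-2$ generators of square $-1$, and the latter algebra acts on $\R^k$ when $n-1\le\rho(k)$. Under either hypothesis, $\mathbb K^{2k}$ is therefore a $\mathcal C$-module. Restricting to the connected group $\Spin(n,1)\subset\mathcal C$ gives a homomorphism
\[
\varphi\colon\Spin(n,1)\to\SL(2k,\mathbb K)
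\]
with finite kernel. After conjugation, we may assume that it respects the Cartan involutions.

Let $e_0,\dots,e_n$ be an orthonormal basis with $e_0$ timelike, and let $c=e_0e_1$. The element $\exp(tc/2)$ translates a geodesic of $\mathbb H^n$ through the base point $o$ by the distance $t$. We have $c^2=1$, and $c$ is conjugate to $-c$ by $e_1e_2$. So $c$ acts with eigenvalues $1$ and $-1$, each of multiplicity $k$. It follows that
\begin{equation}\label{eq:spin}
\mu(\varphi(g))=\tfrac12\,d_{\mathbb H^n}(o,go)\,\mathrm{Diag}(I_k,-I_k).
\end{equation}

Let $\Gamma$ be a torsion-free uniform lattice in $\Spin(n,1)$ \cite{Bor63}. Then $\varphi$ is injective on $\Gamma$, and $\Gamma\backslash\mathbb H^n$ is a closed orientable manifold. The orbit map of $\Gamma$ is a quasi-isometry, so $\varphi(\Gamma)$ is $\{k\}$-Anosov by \eqref{eq:spin}.
\end{proof}

\subsection{Proper actions on \texorpdfstring{$\SL(d,\C)/\SL(d-1,\C)$}{SL(d,C)/SL(d-1,C)}}\label{sec:proper}

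A group acting properly and cocompactly on this space would have virtual cohomological dimension $2d-1$. For $d\ge3$ there is no such group \cite{Ben96,KT24,KMT26}. Because Theorem~\ref{thm:regular} needs only regularity, it measures how far proper actions fall short of that dimension.

\begin{theorem}
Let $d\ge3$ and $n\ge2$. The following are equivalent:
\begin{enumerate}
\item[(i)] Some torsion-free discrete subgroup $\Gamma<\SL(d,\C)$, with $H_n(\Gamma;\Z)$ finitely generated and infinite, acts properly on $\SL(d,\C)/\SL(d-1,\C)$.
\item[(ii)] The number $2^{\lfloor n/2\rfloor}$ divides $d$.
\end{enumerate}
\end{theorem}

\begin{proof}
Write $\mu=(\mu_1\ge\dots\ge\mu_d)$. The set $\mu(\SL(d-1,\C))$ consists of the vectors of $\cham$ with at least one zero coordinate. By the criterion of Benoist and Kobayashi \cite{Ben96,Kob96}, a discrete subgroup $\Gamma$ acts properly if and only if the distance from $\mu(\gamma)$ to this set tends to infinity. Equivalently, $\min_i|\mu_i(\gamma)|\to\infty$.

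If (ii) holds, then $d$ is even, and the group in Proposition~\ref{prop:examples} acts properly by \eqref{eq:spin}.

Conversely, let $\Gamma$ be as in (i). It is not virtually cyclic, since $n\ge2$. The real ranks of $\SL(d,\C)$ and $\SL(d-1,\C)$ differ by one. In this situation Kassel \cite{Kas08} proved that, for all but finitely many $\gamma\in\Gamma$, the vector $\mu(\gamma)$ lies in one $\mathrm i$-invariant component of $\cham\setminus\mu(\SL(d-1,\C))$. The components are the sets $\{\mu_k>0>\mu_{k+1}\}$, and such a set is $\mathrm i$-invariant only if $d=2k$. Properness then gives $\mu_k(\gamma)-\mu_{k+1}(\gamma)\to\infty$, so $\Gamma$ is $\{k\}$-regular. Theorem~\ref{thm:regular} and Lemma~\ref{lem:key}(i) now give (ii).
\end{proof}

\end{document}
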